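# Oort–Tate theory for shtukas and Shimura varieties of Γ₁(p)-type level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Pappas and Rapoport that Shimura varieties with Γ₁(p)-type level have integral models governed by a root stack over the parahoric local model. The proof applies to every parahoric subgroup and every Shimura datum for which the parahoric objects in the conjecture exist. We also prove that the normalized integral models at these levels are Cohen–Macaulay, for Shimura data of abelian type that are tamely ramified at an odd prime $p$.

## 1. Introduction

Fix a Shimura datum whose connected centre has the same split rank over $\mathbb Q$ and $\mathbb R$. This is automatic for Hodge type. Let $G$ be its group over $\mathbb Q_p$, let $\{\mu\}$ be its class of cocharacters, and let $E$ be a $p$-adic completion of the reflex field.

Let $\mathcal G$ be a parahoric model of $G$. Let $\bar T$ be the maximal torus quotient of $\mathcal G_{\mathbb F_p}$, or its quotient by a subtorus. Let $T$ be the torus over $\mathbb Z_p$ lifting $\bar T$, and let
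$$L:T\to T,\qquad t\mapsto \mathrm{Fr}(t)t^{-1}$$
be the lift of the Lang isogeny. It is finite étale, and its kernel $\Delta=\bar T(\mathbb F_p)$ has order prime to $p$.

For sufficiently small $K^p$, put $K=\mathcal G(\mathbb Z_p)K^p$ and $K_1=\ker(K\to\Delta)$. The corresponding Shimura varieties over $E$ form a $\Delta$-torsor
$$X_1\to X.$$
If $\mathcal G$ is Iwahori and $\bar T$ is maximal, then $K_1$ is the pro-$p$ Iwahori level.

### Previous results

Integral models of $X_1$ were constructed from Oort–Tate or Raynaud generators in several PEL cases, notably by Pappas [Pa], Haines–Rapoport [HRa], Shadrach [Sh], Haines–Stroh (see [Ma]) and Liu [Liu].

Marazza [Ma] interpreted the unitary and Siegel models through root stacks. The model is the pullback of a root stack along a section of a gerbe, and the Oort–Tate line bundles supply the section. He showed that these models are rarely normal, and computed the normalization in signature $(1,n-1)$.

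Pappas and Rapoport [PR26] defined a root stack for general $(\mathcal G,\mu)$ and conjectured that it always governs a model of $X_1$. They proved this for PEL data with $p\ne2$, $G$ tame and $\mathcal G$ Iwahori, under a further condition which makes $T$ an induced torus. They also remark that there seems to be no systematic way to analyze the normalization.

### The data in the conjecture

Let $M$ be the local model of $(\mathcal G,\mu)$ [AGLR, GL]. It is normal, with reduced special fibre. Each component $Z_{\mu'}$ of its geometric special fibre determines a vector $\nu(\mu')\in X_*(T)_{\mathbb Q}$; see §2. Valuations denoted $\operatorname{val}$ satisfy $\operatorname{val}(p)=1$. The conjecture is formulated in terms of three objects.

**(S)** The canonical model $\mathscr S$ of $X$ over $O_E$ [PR24]. We use that it is normal, flat and of finite type, and carries a $\mathcal G$-shtuka bounded by $\mu$ extending the natural one on $X$. As $K^p$ varies, these models form a Hecke-equivariant tower with finite étale transition maps.

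**(LM)** Its local model diagram: a smooth morphism $\varphi:\mathscr S\to\mathfrak M=[M/\mathcal G]$, compatible with the tower, and compatible with the shtuka in the sense of [PR24, Definition 4.9.1].

**(D)** The divisor torsor of [PR26, §1.3], denoted $\mathrm P^{(-1)}_{\mathcal G,\mu}$ there. This is a $\mathcal G$-equivariant $T$-torsor $P$ on $M$ with a $\mathcal G$-invariant, $T$-equivariant map $\delta:P_E\to T_E$. For every local section $\sigma$ of $P$, the valuation of $\delta(\sigma)$ along $Z_{\mu'}$ is $\nu(\mu')$.

Let $Y$ be any normal affine toric embedding of $T_{O_E}$ such that $\delta$ extends to $P\to Y$. This includes the toric schemes of [PR26]. Let $\tilde Y\to Y$ be the normalization of $Y$ in $L$. The root stack is
$$\mathfrak M^{\sqrt Y}=\mathfrak M\times_{[Y/T]}[\tilde Y/T].$$

### New results

The first theorem replaces Oort–Tate theory. It needs no moduli interpretation and no restriction on $p$ or $G$.

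**Theorem A.** *Assume (S). Étale locally on $\mathscr S$, the torsor $X_1$ is isomorphic to $L^{-1}(d)$ for some $d\in T(\mathcal O_{\mathscr S}[1/p])$.*

**Theorem B** (the conjecture of [PR26, §1.6]). *Given (S), (LM) and (D), there is for every $Y$ a model $\mathscr S_1$ of $X_1$ over $O_E$ with the following properties.*

1. *The map $X_1\to X$ extends to a finite morphism $\mathscr S_1\to\mathscr S$.*
2. *The action of $\Delta$ extends, and $\mathscr S_1/\Delta=\mathscr S$.*
3. *The prime-to-$p$ Hecke action extends to the tower of the $\mathscr S_1$, compatibly with (1) and (2).*
4. *There is a smooth morphism $\mathscr S_1\to\mathfrak M^{\sqrt Y}$ over $\varphi$ which induces an isomorphism*
$$[\mathscr S_1/\Delta]\simeq\mathscr S\times_{\mathfrak M}\mathfrak M^{\sqrt Y}.$$

The object (S) exists for all data of Hodge type [DHKZ], and for abelian type if $p>2$ [DY]. The object (LM) exists for Hodge type under the hypotheses of [DHKZ, Theorem II]. The object (D) exists if $G$ is tame and $p\nmid|\pi_1(G_{\rm der})|$ [PR26]. Under these hypotheses Theorem B is therefore unconditional, including non-PEL data and non-Iwahori levels. The existence of (S), (LM) and (D) in general is the subject of separate conjectures at parahoric level, which we do not address.

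**Theorem C.** *Suppose that the Shimura datum is of abelian type, that $p>2$, and that $G$ splits over a tamely ramified extension. For every parahoric $\mathcal G$ and every level $K_1\subset K'\subset K$, the normalization of $\mathscr S$ in the Shimura variety of level $K'$ is Cohen–Macaulay.*

Theorem C does not assume (LM) or (D). It applies, for example, to the normalization of the Haines–Stroh Siegel model in every genus. That model itself is not even reduced in genus at least two [Ma]. Formula (2) in §5 describes the normalization explicitly.

We follow Marazza's construction, but obtain the section of the gerbe from the shtuka. The shtuka gives a Lang equation for $X_1$ after tilting. We untilt this equation modulo principal units (§3) and compute its divisor with highest weight vectors (§4). Theorem C is proved by transferring divisorial sheaves to equal characteristic (§6).

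## 2. Conventions and facts about shtukas

Put $k=\bar{\mathbb F}_p$, $W=W(k)$ and $\breve F=W[1/p]$. Choose a maximal $\breve F$-split torus $S$ whose apartment contains the facet of $\mathcal G$. Its centralizer $H$ is a maximal torus.

Let $\Lambda$ be the set of $\mu'\in X_*(H)\cap\{\mu\}$ that are dominant for some $\breve F$-rational Borel subgroup containing $H$. For $\mu'\in\Lambda$, let $t_{\mu'}\in H(\breve F)$ represent the corresponding translation in the Iwahori–Weyl group. Thus
$$\operatorname{val}\lambda(t_{\mu'})=\langle\lambda,\mu'\rangle$$
for every $\breve F$-rational character $\lambda$ of $H$.

The components of $M_k$ are the closures $Z_{\mu'}$ of the orbits of the $t_{\mu'}$. The inertia average of $\mu'$ lies in $X_*(S)_{\mathbb Q}$, and $\nu(\mu')$ is its image under $S_k\to\bar T_k$.

We use three facts. Perfectoid rings are meant in the integral sense, so perfect fields are included. We write $\xi$ for a generator of $\ker(W(R^\flat)\to R)$.

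**(F1)** By Güthge's equivalence between shtukas and perfect-prismatic $F$-crystals [Gü], the shtuka assigns to each perfectoid ring $R$ over $\mathscr S$ a $\mathcal G$-torsor $\mathcal P_R$ over $W(R^\flat)$ and an isomorphism
$$\Phi:\phi^*\mathcal P_R[1/\xi]\simeq\mathcal P_R[1/\xi].$$
These are compatible with base change in $R$. For a section $\epsilon$ of $\mathcal P_R$, define $h\in\mathcal G(W(R^\flat)[1/\xi])$ by $\Phi(\phi^*\epsilon)=\epsilon h^{-1}$.

**(F2)** Suppose that $R$ is $p$-torsion free and that $\varpi\in R^\flat$ satisfies $\varpi^\sharp=p$. Take $\xi=p-[\varpi]$. Under tilting, the natural $\mathcal G(\mathbb Z_p)$-torsor over $R[1/p]$ corresponds, functorially in $R$, to the torsor of $\Phi$-fixed sections of $\mathcal P_R$ over $W(R^\flat[1/\varpi])$ [PR24, §2.5].

Reduce modulo $p$ and push out to $T$, denoting this operation by a bar. Then $X_1$ corresponds to the torsor of sections $\bar\epsilon z$ with
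$$L(z)=\bar h,\qquad \bar h\in T(R^\flat[1/\varpi]).$$

**(F3)** Let $R=O_C$, where $C/\breve E$ is complete and algebraically closed, with residue field $\kappa$. Boundedness by $\mu$ gives
$$h\in G(B_{\rm dR}^+)\,\mu(\xi)\,G(B_{\rm dR}^+).$$
If $\varphi$ sends the closed point to the orbit of $t_{\mu'}$, the compatibility in (LM) says that the image of $h$ in $G(W(\kappa)[1/p])$ lies in
$$\mathcal G(W(\kappa))\,t_{\mu'}\,\mathcal G(W(\kappa)).$$

With these signs, $\mathbb Z_p(1)$ has $\mu=1$, and the isocrystals lie in $B(G,\mu^{-1})$, as in [PR24].

## 3. Untilting the Lang equation

Let $A$ be the strict henselization of $\mathscr S$ at a point of $\mathscr S(k)$. Let $A^+$ be its integral closure in an algebraic closure of its fraction field. Put $\Gamma=\operatorname{Aut}(A^+/A)$, and let $R$ be the $p$-adic completion of $A^+$.

The ring $R$ is perfectoid and $p$-torsion free. The rings $A^+$, $R$, $R^\flat$ and $W(R^\flat)$ are henselian local with residue field $k$, on which $\Gamma$ acts trivially. In particular, $\mathcal P_R$ has a section $\epsilon$, which gives an element $\bar h$ as above.

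For a height one prime $\mathfrak Q\ni p$ of $A^+$, the completion of $A^+_{\mathfrak Q}$ is a ring $O_C$ as in (F3). The map $R^\flat\to O_C^\flat$ defines $\operatorname{val}_{\mathfrak Q}(\bar h)\in X_*(T)_{\mathbb R}$, with $\operatorname{val}(\varpi)=1$.

**Proposition 3.1.**

(a) *There is $d\in T(A[1/p])$ such that $X_1|_{A[1/p]}\simeq L^{-1}(d)$.*

(b) *Such an isomorphism exists for every $d\in T(A[1/p])$ satisfying $\operatorname{val}_{\mathfrak Q}(d)=\operatorname{val}_{\mathfrak Q}(\bar h)$ for all $\mathfrak Q$.*

*Proof.* For a local ring $B$ with residue field $k$, write $T^1(B)=\ker(T(B)\to T(k))$. We compare units and tilted units modulo principal units, a device also used by Heuer [He].

*Step 1: approximation.* We claim that
$$A^+[1/p]^\times/(1+\mathfrak m_{A^+})\longrightarrow R[1/p]^\times/(1+\mathfrak m_R)$$
is bijective. Injectivity follows from $A^+/p^n=R/p^n$.

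For surjectivity, it suffices to treat $a\in R$ with $ab=p^n$ for some $b\in R$. Choose $a',b'\in A^+$ congruent to $a,b$ modulo $p^{n+1}$. Then $a'b'\in p^n(1+pA^+)$, so $a'$ is a unit of $A^+[1/p]$. Moreover $a'/a\in1+pR$. This proves the claim.

The torus $T$ is split over $A$ and over $k$. Tensoring the multiplicative map $\sharp$ with $X_*(T)$ therefore gives a $\Gamma$-equivariant homomorphism
$$T(R^\flat[1/\varpi])/T^1(R^\flat)\longrightarrow T(A^+[1/p])/T^1(A^+).$$
It commutes with $L$, since $L$ acts through $X_*(T)$. It preserves each $\operatorname{val}_{\mathfrak Q}$ and is the identity on $\Delta$.

*Step 2: the Galois action.* Choose a point $x_1\in X_1(A^+[1/p])$ above the tautological point of $X$. Write $\gamma(x_1)=x_1\rho(\gamma)$. The character $\rho:\Gamma\to\Delta$ determines the torsor $X_1|_{A[1/p]}$, because $A$ is normal.

By (F2), $x_1$ gives $z\in T(R^\flat[1/\varpi])$ with
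$$L(z)=\bar h,\qquad \gamma(\bar\epsilon z)=\bar\epsilon z\rho(\gamma).$$
The map $R\to k$ is $\Gamma$-invariant. By (F1), $\gamma(\epsilon)$ and $\epsilon$ therefore induce the same section of $\mathcal P_k$. Hence $\gamma(\bar\epsilon)\in\bar\epsilon\,T^1(R^\flat)$, and $\gamma(z)\equiv z\rho(\gamma)$ modulo $T^1(R^\flat)$.

Step 1 now gives $w\in T(A^+[1/p])$ such that
$$\gamma(w)\equiv w\rho(\gamma)\pmod{T^1(A^+)},\qquad \operatorname{val}_{\mathfrak Q}L(w)=\operatorname{val}_{\mathfrak Q}\bar h.\tag{1}$$
Choose a finite Galois extension of $\operatorname{Frac}A$ over which $w$ is defined and $\rho$ is trivial. Let $\Gamma_0$ be its group, and let $B$ be the normalization of $A$ in it. This is a noetherian, normal, strictly henselian local ring.

*Step 3: proof of (a).* The elements $c_\gamma=\gamma(w)w^{-1}\rho(\gamma)^{-1}$ form a cocycle of $\Gamma_0$ in $T^1(B)$. By Hensel's lemma, $T^1(B)$ is a $\mathbb Z_{(p)}$-module. The class of $c$ is therefore killed by a power $q$ of $p$, and we may take $q\equiv1\pmod{|\Delta|}$.

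Write $c_\gamma^q=\gamma(u)/u$ with $u\in T^1(B)$. Then $y=w^q/u$ satisfies $\gamma(y)=y\rho(\gamma)$. Thus $d=L(y)$ lies in $T(A[1/p])$, and $L^{-1}(d)$ has character $\rho$.

*Step 4: proof of (b).* By (1), $L(w)/d$ has valuation zero at every height one prime of $B$ containing $p$. By normality it lies in $T(B)$. As $B$ is strictly henselian, it equals $L(u)$ for some $u\in T(B)$.

Put $y=w/u$, so that $L(y)=d$. Since $\gamma(u)\equiv u$ modulo $T^1(B)$, we get
$$\gamma(y)y^{-1}\rho(\gamma)^{-1}\in\Delta\cap T^1(B)=\{1\}.$$
Again $L^{-1}(d)$ has character $\rho$. ∎

The isomorphism in (a) spreads out to an étale neighbourhood. On the generic fibre the assertion of Theorem A is trivial. This proves Theorem A.

## 4. The divisor of the Lang equation

**Proposition 4.1.** *Put $A_{\inf}=W(O_C^\flat)$. If $h\in\mathcal G(A_{\inf}[1/\xi])$ satisfies both conditions in (F3), then $\operatorname{val}(\bar h)=\nu(\mu')$.*

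*Proof.* The map $\mathcal G(A_{\inf})\to\mathcal G(W(\kappa))$ is surjective, by smoothness and Hensel's lemma. Multiplying $h$ on either side by $\mathcal G(A_{\inf})$ does not change $\operatorname{val}(\bar h)$. We may therefore assume that $h$ specializes to $t_{\mu'}$.

Choose a rational Borel subgroup $HU^+$ for which $\mu'$ is antidominant. By [BT, §§3.8, 4.6], $\mathcal G_W$ has an affine open big cell
$$\Omega=\mathcal U^-\times\mathcal H\times\mathcal U^+$$
with generic fibre $U^-HU^+$. Here $\mathcal H$ is the connected Néron model of $H$. The groups $\mathcal U_k^\pm$ are unipotent, and $\mathcal H_k$ is the product of $S_k$ and a unipotent group.

Let $\lambda$ be a dominant $\breve F$-rational character of $H$. The irreducible representation $V_\lambda$ of highest weight $\lambda$ has a matrix coefficient $f_\lambda\in\breve F[G]$ with
$$f_\lambda(u^-su^+)=\lambda(s).$$
It is regular on $\Omega$ and on the generic fibre. Their union has complement of codimension at least two, so $f_\lambda$ is regular on $\mathcal G_W$.

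Put $a=\langle\lambda,\mu'\rangle$. Every weight of $V_\lambda$ pairs with $\mu'$ to at least $a$. The first condition in (F3) thus gives
$$\xi^{-a}f_\lambda(h)\in A_{\inf}[1/\xi]\cap B_{\rm dR}^+=A_{\inf}.$$
The image of this element in $W(\kappa)$ is the unit $p^{-a}\lambda(t_{\mu'})$. Since $A_{\inf}$ is local,
$$f_\lambda(h)\in\xi^{\langle\lambda,\mu'\rangle}A_{\inf}^\times.$$

The complement of the affine open $\Omega$ has pure codimension one and does not contain the irreducible special fibre. It is therefore the closure of $G\setminus U^-HU^+$. For strictly dominant $\lambda$, the function $f_\lambda$ vanishes on this complement. But $f_\lambda(h)$ is a unit of $A_{\inf}[1/\xi]$. Hence $h$ factors through $\Omega$.

Write $h=u^-su^+$. Then
$$\lambda(s)\in\xi^{\langle\lambda,\mu'\rangle}A_{\inf}^\times$$
for all dominant rational $\lambda$, and so for all rational $\lambda$.

Finally, let $\chi\in X^*(T)$, viewed as a character of $\mathcal G_k$. It is trivial on $\mathcal U_k^\pm$. Choose $n>0$ and a rational character $\lambda$ of $H$ with $\lambda|_S=n\chi|_S$. Then $\lambda$ and $n\chi$ agree on $\mathcal H_k$. Reducing modulo $p$, where $\xi$ becomes $-\varpi$, we obtain
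$$n\operatorname{val}\chi(\bar h)=\langle\lambda,\mu'\rangle=n\langle\chi,\nu(\mu')\rangle.\qquad∎$$

## 5. Proof of Theorem B

Write $(P,\delta)$ also for the pullback of (D) to $\mathscr S$. For $U$ étale over $\mathscr S$, let $Q(U)$ be the set of pairs $(\sigma,z)$, where $\sigma\in P(U)$ and
$$z:X_1|_{U_E}\to T$$
is a $\Delta$-equivariant map with $L\circ z=\delta(\sigma)$. Let $T$ act by $(\sigma,z)t=(\sigma L(t),zt)$. The sheaf $Q$ takes the place of the Oort–Tate line bundles.

**Lemma 5.1.** *The sheaf $Q$ is a $T$-torsor, and $L_*Q=P$.*

*Proof.* Take two sections $(\sigma,z)$ and $(\sigma',z')$. The ratio $t=z'/z$ is $\Delta$-invariant, so it lies in $T(U_E)$. Also $L(t)=\sigma'/\sigma$ lies in $T(U)$. Since $L$ is finite and $U$ is normal, $t\in T(U)$. Thus the action is simply transitive whenever $Q(U)$ is nonempty.

Local sections clearly exist on the generic fibre. Let $A$ be as in §3 and choose $\sigma\in P(A)$. Each prime $\mathfrak Q$ lies over a generic point of the special fibre of $\mathscr S$. As $\varphi$ is smooth, it sends this point to the open orbit of some $Z_{\mu'}$. By (D) and Proposition 4.1,
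$$\operatorname{val}_{\mathfrak Q}\delta(\sigma)=\nu(\mu')=\operatorname{val}_{\mathfrak Q}\bar h.$$
Proposition 3.1(b) supplies $z$, and $(\sigma,z)$ spreads out to an étale neighbourhood. The projection $(\sigma,z)\mapsto\sigma$ identifies $L_*Q$ with $P$. ∎

As in [Ma, §2.1], factor the Lang map of stacks as
$$[\tilde Y/T]\longrightarrow[Y/_{L}\,T]\longrightarrow[Y/T],$$
where $T$ acts through $L$ in the middle term. The first map is finite. The second is the $\Delta$-gerbe of lifts of the universal torsor along $L$. The torsor $Q$ is a section of this gerbe over $\mathscr S$. Use it to define
$$\mathscr S_1=\mathscr S\times_{[Y/_{L}\,T]}[\tilde Y/T].$$

A section $(\sigma,z)\in Q(U)$ identifies $\mathscr S_1|_U$ with $U\times_{\delta(\sigma),Y}\tilde Y$. The group $\Delta$ acts through $\tilde Y$. The map $z$ identifies $X_1|_{U_E}$ equivariantly with the generic fibre. Changing the section by $t$ multiplies both identifications by $t$, so they glue. This proves (1).

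We have $\tilde Y/\Delta=Y$. Since $|\Delta|$ is invertible, taking invariants commutes with base change. This proves (2).

A section of a $\Delta$-gerbe is a $\Delta$-torsor over the gerbe. By base change,
$$\mathscr S_1\longrightarrow\mathscr S\times_{[Y/T]}[\tilde Y/T]=\mathscr S\times_{\mathfrak M}\mathfrak M^{\sqrt Y}$$
is a $\Delta$-torsor. The target is smooth over $\mathfrak M^{\sqrt Y}$, which proves (4).

The definition of $Q$ involves no choices and commutes with étale base change. The transition maps and Hecke operators preserve $(X_1,P,\delta)$, so they lift compatibly to $Q$ and to $\mathscr S_1$. This proves (3). ∎

### The normalization

Now assume only (S). Let $A$ and $d$ be as in Proposition 3.1, and put $N=|\Delta|$. If $z$ is the tautological point of $L^{-1}(d)$, the coordinate ring of this torsor is
$$\bigoplus_{\chi}A[1/p]\,\chi(z),$$
where $\chi$ runs over representatives of $X^*(T)/L^*X^*(T)$. Each $f_\chi=\chi(z)^N$ lies in $A[1/p]^\times$.

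The normalization $A_1$ of $A$ in this ring is the sum of its $\Delta$-eigenspaces. An element $a\chi(z)$ is integral exactly when $a^Nf_\chi\in A$. Hence
$$A_1=\bigoplus_\chi A\left(\left\lfloor\tfrac1N\operatorname{div}f_\chi\right\rfloor\right)\chi(z).\tag{2}$$
Under (LM) and (D) we may take $d=\delta(\sigma)$. The coefficient of $\frac1N\operatorname{div}f_\chi$ along $Z_{\mu'}$ is then $e(E/\mathbb Q_p)\langle(L^*)^{-1}\chi,\nu(\mu')\rangle$.

## 6. Proof of Theorem C

Assume the hypotheses of Theorem C. The models of [KPZ, Theorem 1.1.2] are étale locally isomorphic to $M$, and they satisfy (S) by [DY]. The normalization at level $K'$ is given by a direct summand of (2). It therefore suffices to prove the following statement, in which "CM" means maximal Cohen–Macaulay.

**Theorem 6.1.** *Let $A$ be the completed local ring of $M_{O_{\breve E}}$ at a closed point. If $f\in A[1/p]^\times$ and $p\nmid N$, then*
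$$A\left(\left\lfloor\tfrac1N\operatorname{div}f\right\rfloor\right)=\{a\in A[1/p]:a^Nf\in A\}$$
*is CM.*

We may make a tame extension of $O_{\breve E}$. Indeed, the original module is the module of Galois invariants of the new one, and so is a direct summand of it.

Up to base change, the local model depends only on the adjoint data. Passing to a tame $z$-extension, we may assume that $G_{\rm der}$ is simply connected. Then $M$ is the Pappas–Zhu local model [HPR, §2]. Choose $m$ prime to $p$ such that $G$ splits over $\breve F(p^{1/m})$. From now on, $M$ denotes the model over $W[p^{1/m}]$.

### 6.1. A two-parameter family

We use the following results of [PZ, §§4, 6, 9]. There is a smooth affine group scheme over $W[u]$ specializing to $\mathcal G_W$ at $u=p$. It becomes split reductive over $W[\tilde u^{\pm1}]$, where $\tilde u^m=u$. Its affine Grassmannian is ind-projective over $W[u]$. The fibres at $u=0$, over $k$ and over $\breve F$, are partial affine flag varieties with the same Iwahori–Weyl combinatorics. The special fibre $Z$ of $M$ is the reduced union of the Schubert varieties $Z_{\mu'}$, and these are normal.

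Pull this Grassmannian back to $\mathbb B=\operatorname{Spec}W[[v]]$ by $u\mapsto v^m$. Over $v\ne0$ it contains the smooth flag scheme attached to $\mu$. Let $\mathcal M$ be the closure of that scheme.

By definition, $M$ is the closure of its fibre over $v^m=p$. The closure of its fibre over $k((v))$ is the equal characteristic local model $M^\flat$ over $k[[v]]$.

For $\mu'\in\Lambda$, the norm of $\mu'(\tilde u-v)$ along $W[\tilde u]/W[u]$ is a loop in the maximal torus. It defines a section of $\mathcal M\to\mathbb B$. This section is the point $\mu'$ of the flag scheme where $v\ne0$, and is $t_{\mu'}$ where $v=0$.

**Lemma 6.2.** *The scheme $\mathcal M$ is normal and flat over $\mathbb B$, with closed fibre $Z$. Thus $M=V(v^m-p)$ and $M^\flat=V(p)$. Reduction modulo $p$ gives a bijection from the components $\mathcal Z_i$ of $V(v)$ to the components $Z_i$ of $Z$.*

*Proof.* Over $v\ne0$, the family defines a section of the Hilbert scheme of $\mathcal M/\mathbb B$. Let $\mathbb B'$ be its closure, which is projective and birational over $\mathbb B$.

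The universal family over $\mathbb B'$ is flat, so it is the closure of its part over $v\ne0$. It therefore contains the sections above and is stable under the positive loop group. Hence its fibre at any closed point contains $Z$. This fibre has the same Hilbert polynomial as $Z$, because $M$ is flat. So it equals $Z$.

Thus $\mathbb B'$ has a single closed point and is finite over $\mathbb B$. As $\mathbb B$ is normal, $\mathbb B'=\mathbb B$. This proves flatness and identifies the closed fibre. Normality follows because $V(v)$ is reduced and its complement is regular.

The family is smooth at the generic point of each $Z_i$, so $Z_i$ lies in exactly one component of $V(v)$. Conversely, each component of $V(v)$ reduces to a nonempty union of the $Z_i$. The characteristic zero fibre of $V(v)$ contains the Schubert varieties of the $t_{\mu'}$, which have the same number and dimension as the $Z_i$. This gives the bijection. ∎

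### 6.2. Equal characteristic

Since $p>2$, the scheme $M^\flat$ has a Frobenius splitting $\psi$ compatible with $Z$ ([Zhu, Theorem 6.5] and [HRi, §5]). For $q=p^r$, put $\psi_q=\psi^r$. Along each $Z_i$, every rational function $b$ satisfies
$$\operatorname{ord}\psi_q(b)\ge\operatorname{ord}(b)/q.\tag{3}$$
Indeed, write $\operatorname{ord}b=qj+l$ with $1\le l\le q$. Compatibility with the ideal $(v)$ gives $\operatorname{ord}\psi_q(b)\ge j+1$. The choice of $m$ is immaterial here: a compatible splitting extends to a tame root of $v$ over the étale locus $v\ne0$, and the extension still satisfies (3).

The next lemma adapts a Frobenius argument for depth; compare [PS] and [HRi, §5].

**Lemma 6.3.** *Let $D=\sum n_iZ_i$ be Cartier on $M^\flat$ at $y$, and let $p\nmid N$. Then $J=\mathcal O_{M^\flat}(\lfloor D/N\rfloor)$ is CM at $y$.*

*Proof.* Let $g$ be a local equation for $D$. If the assertion fails, localize at a generic point of the non-CM locus. This point lies in $Z$. The local cohomology modules of $J$ below the top degree now have finite length, so they are killed by some $v^c$.

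Choose $q=p^r>cN$ with $q\equiv1\pmod N$, and consider
$$J\to F^r_*J,\qquad a\mapsto v^c\,a^qg^{(q-1)/N}.$$
The element $a^qg^{(q-1)/N}$ already lies in $J$. So this map factors through multiplication by $v^c$, and it kills the lower local cohomology.

On the other hand, it has the retraction
$$b\mapsto b'=\psi_q\left(b\,v^{-c}g^{-(q-1)/N}\right).$$
To see that $b'\in J$, note that $\operatorname{ord}_{Z_i}b\ge-n_i/N$. By (3),
$$\operatorname{ord}_{Z_i}b'+n_i/N\ge-c/q>-1/N.$$
The left side lies in $\frac1N\mathbb Z$, so it is nonnegative. The lower local cohomology therefore vanishes, a contradiction. ∎

### 6.3. Codimension one in the special fibre

For integers $n_i$, write $\mathcal D=\sum n_i\mathcal Z_i$ on $\mathcal M$, and $D=\sum n_iZ_i$ on either $M$ or $M^\flat$.

**Lemma 6.4.** *The sheaf $\mathcal O_{\mathcal M}(\mathcal D)$ is CM at every point $\eta\in Z$ of codimension at most one in $Z$.*

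*Proof.* Suppose that $\eta$ lies on only one $Z_i$. Since $Z_i$ is normal, the family is smooth at $\eta$. Near $\eta$, the divisor $\mathcal D$ is a multiple of $\operatorname{div}v$, and the assertion follows.

Otherwise $\eta$ is the generic point of an orbit $O$ of codimension one. We first show that exactly two components contain it.

The two-dimensional ring $\mathcal O_{M^\flat,\eta}$ is regular away from $v=0$. By (3), the map $b\mapsto\psi(b/v)$ preserves this ring, and it sends $v$ to $1$. So the ring is strongly $F$-regular [HH, Theorem 3.3]. It therefore has a rational singularity [Sm] and is $\mathbb Q$-factorial [Lip, §17]. Its pair with $Z$ is $F$-pure, hence log canonical [HW, Theorem 3.3]. The reduced boundary of a log canonical surface pair has at most two branches [Ko, Theorem 2.31].

Call the two components $Z_1$ and $Z_2$. They are smooth along $O$, by normality and homogeneity. Their intersection is compatibly split, hence reduced. At a point $y\in O(k)$ we thus have
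$$\widehat{\mathcal O}_{Z,y}\simeq k[[a,b,s_1,\dots,s_l]]/(ab).$$
Here we may take the $s_j$ to be local functions on $\mathcal M$ restricting to coordinates on $O$. The slice $\mathcal N=V(s_1,\dots,s_l)$ is flat over $\mathbb B$ at $y$, and its closed fibre has a node there.

Let $\mathcal K$ be a smooth finite type quotient of the positive loop group through which it acts on $\mathcal M$. Consider the map of smooth $\mathcal M$-schemes
$$\mathcal K\times_{\mathbb B}\mathcal M\dashrightarrow\mathbb A^l_{\mathcal M},\qquad(g,x)\mapsto\big(x,(s_j(g^{-1}x))_j\big).$$
It is smooth at $(1,y)$, because orbit maps in affine flag varieties are smooth. Pulling back the zero section shows that the action map $\mathcal K\times_{\mathbb B}\mathcal N\to\mathcal M$ is smooth at $(1,y)$. In particular, near $y$ the slice $\mathcal N$ is smooth over $v\ne0$.

By the deformation theory of a node,
$$\widehat{\mathcal O}_{\mathcal N,y}\simeq W[[v,a,b]]/(ab-c),\qquad c\in W[[v]].$$
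Smoothness over $v\ne0$ forces $c$ to be a unit times $v^n$ for some $n\ge1$. After smooth pullback and completion, $\mathcal M$ therefore becomes the spectrum of a power series ring over $W[[v,a,b]]/(ab-v^n)$.

In this ring, the module of any divisor supported on $v=0$ is either free or isomorphic to $(a,v^j)$ with $0<j<n$. The quotient by $(a,v^j)$ is Cohen–Macaulay of codimension one, so the ideal is CM. Thus $\mathcal O_{\mathcal M}(\mathcal D)$ is CM at $y$, and hence at $\eta$. ∎

### 6.4. Transfer between the characteristics

**Proposition 6.5.** *Let $y\in Z$. Then $\mathcal O_M(D)$ is CM at $y$ if and only if $\mathcal O_{M^\flat}(D)$ is. In that case the two stalks have the same minimal number of generators.*

*Proof.* We use a local Lefschetz argument in the style of [SGA2]. Put $\mathcal F=\mathcal O_{\mathcal M}(\mathcal D)_y$. Let $t$ be $p$ or $v^m-p$, and let $F_t$ be the stalk at $y$ of $\mathcal O(D)$ on $V(t)$.

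The module $\mathcal F/t$ is torsion free. It agrees with $F_t$ wherever $\mathcal M\to\mathbb B$ is smooth, so $F_t$ is its reflexive hull. We obtain an exact sequence
$$0\to\mathcal F/t\to F_t\to C\to0.$$
If $\mathcal F$ is CM, then so is $\mathcal F/t$, and $C=0$. The same holds after localization. By Lemma 6.4, the support of $C$ therefore always has codimension at least three in $V(t)$.

Conversely, suppose that $F_t$ is CM and $C\ne0$. Localize at a minimal prime $\mathfrak n$ of the support of $C$. Then $C$ has finite length and $F_t$ has depth at least three. Hence
$$H^1_{\mathfrak n}(\mathcal F/t)=C,\qquad H^2_{\mathfrak n}(\mathcal F/t)=0.$$
As $\mathcal F$ is reflexive, $H^1_{\mathfrak n}(\mathcal F)=0$. We get an exact sequence
$$0\to C\to H^2_{\mathfrak n}(\mathcal F)\xrightarrow{\,t\,}H^2_{\mathfrak n}(\mathcal F)\to0.$$
By local duality, $H^2_{\mathfrak n}(\mathcal F)$ has finite length, since $\mathcal F$ satisfies $S_2$ and has dimension at least three. Nakayama's lemma shows that it vanishes. So $C=0$, a contradiction.

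Thus, for either choice of $t$, the module $F_t$ is CM exactly when $\mathcal F$ is, and then $F_t=\mathcal F/t$. Both assertions follow. ∎

*Proof of Theorem 6.1.* Let $y$ be the closed point in question. Lemma 6.3 and Proposition 6.5 with $D=0$ recover the known fact that $M$ is Cohen–Macaulay.

The $Z_i$ are normal, hence analytically irreducible. So $\operatorname{div}f$ is the pullback of a divisor $D=\sum n_iZ_i$ on $M$, which is Cartier at $y$ by faithful flatness.

The stalk $\mathcal O_M(D)_y$ is CM and has one generator. By Proposition 6.5, $D$ is also Cartier on $M^\flat$ at $y$. By Lemma 6.3, $\mathcal O_{M^\flat}(\lfloor D/N\rfloor)$ is CM at $y$. Applying Proposition 6.5 to $\lfloor D/N\rfloor$ shows that $\mathcal O_M(\lfloor D/N\rfloor)$ is CM at $y$. Completing at $y$ proves Theorem 6.1, and with it Theorem C. ∎
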